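\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{bSemCon}{B-Semiampleness Conjecture}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{const}[thm]{Construction}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathcal M}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\title[On the semiampleness of the moduli part]{On the semiampleness of the moduli part in positive and mixed characteristic}
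\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The moduli part of a semistable lc-trivial fibration is semiample in every positive characteristic, whatever the dimensions of the base and of the fibres. For families of slc Calabi--Yau pairs whose fibres have log resolutions, for instance in relative dimension at most 3, this holds over any Noetherian base of characteristic $p$, and also in mixed characteristic. The same method extends Keel's theorem on the relative dualising sheaf from stable curves to $F$-pure stable pairs of any dimension.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $f\colon(X,\Delta)\to Y$ be an lc-trivial fibration, so that the general fibre is a log Calabi--Yau pair. The canonical bundle formula reads
$$K_X+\Delta\sim_\Q f^*(K_Y+B_Y+M_Y).$$
The discriminant $B_Y$ records the singular fibres, while the moduli part $M_Y$ should come from an ample class on a moduli space of the fibres. The formula goes back to Kodaira, and its general form is due to Kawamata and Ambro \cite{Kaw98,Amb04,Amb05}. The expectation on $M_Y$ was made precise in \cite[Conjecture 7.13]{PS09}.

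\begin{bSemCon}
If $\Delta$ is effective on the generic fibre, then the moduli part is semiample on every Ambro model.
\end{bSemCon}

Over $\mathbb C$, Floris \cite{Flo21}, continuing \cite{FL19}, considered klt-trivial fibrations with $M_Y$ big. She proved that after a birational base change $M_Y$ is semiample on its augmented base locus, provided that $\dim Y=2$, or that $\dim Y=3$ and the fibres have dimension at most $3$. The conjecture over $\mathbb C$ has since been proved by Bakker, Filipazzi, Mauri and Tsimerman \cite{BFMT25}; see \cite{HLS26} for another proof. All these arguments rest on Hodge theory.

Much less is available in characteristic $p$. Relative dimension one is treated in \cite{CTX15,Wit21}, and Frobenius split fibres in \cite{DS17}. Patakfalvi \cite{Pat14} proved nefness for families with $F$-pure fibres. Benozzo \cite{Ben23} proved nefness over curves for $p>2$, assuming log resolutions and the minimal model program.

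We prove semiampleness on the whole base, for every prime $p$, and without assuming that $M_Y$ is big or that the fibres are klt. One adjustment is forced by wild ramification (Example \ref{exa:wild}): on an Ambro model we require the moduli part to commute with all alterations of the base. Over $\mathbb C$ this is the usual notion.

\begin{thmA}\label{thm:A}
Let $f\colon(X,\Delta)\to Y$ be an lc-trivial fibration of relative dimension $d$ over an algebraically closed field of characteristic $p>0$, with $\Delta$ effective on the generic fibre.
\begin{enumerate}
\item If $f$ has a semistable model over $Y$, then $Y$ is an Ambro model and $M_Y$ is semiample.
\item Assume that $d\le2$, or that log resolutions exist in characteristic $p$ up to dimension $\dim X$. If $Y$ is an Ambro model, then $M_Y$ is semiample.
\item If $Y$ is a curve, and the geometric generic fibre is log canonical and has a log resolution, then $M_Y$ is an ample $\mathbb R$-divisor or $M_Y\sim_\Q0$.
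\end{enumerate}
\end{thmA}

The main difficulty in \cite{Flo21} is to glue sections over a reducible divisor. Our sections are given by universal polynomials, so they need no gluing. For families in the sense of Definition \ref{dfn:family}, the base may therefore be reducible or non-reduced. This is what gives access to mixed characteristic.

\begin{thmA}\label{thm:B}
Let $f\colon(X,\Delta)\to S$ be a family of slc pairs such that $\OO_X(r(K_{X/S}+\Delta))\cong f^*\lambda$ for a line bundle $\lambda$ on $S$. Assume that the normalised geometric fibres over the closed points have log resolutions; this is automatic in relative dimension at most $3$. Then $\lambda$ is semiample in each of the following cases:
\begin{enumerate}
\item $S$ is a Noetherian scheme over $\Fp$;
\item $S$ is normal, integral, flat and projective over $\Z[1/N]$ for some $N\geq1$, and the generic fibre of $f$ is normal.
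\end{enumerate}
\end{thmA}

When the fibres of a family are not Calabi--Yau, the moduli part lives on the total space, where it is $K_{X/S}+\Delta$ \cite{ACSS21}. Keel \cite{Kee99} showed that for stable curves this divisor is semiample in characteristic $p$, and that it need not be in characteristic $0$. We obtain his theorem in every dimension.

\begin{thmA}\label{thm:C}
Let $f\colon(X,\Delta)\to S$ be a family of slc pairs over a Noetherian $\Fp$-scheme, of index prime to $p$. If $K_{X/S}+\Delta$ is $f$-ample and the geometric fibres are sharply $F$-pure, then $K_{X/S}+\Delta$ is semiample on $X$.
\end{thmA}

We do not prove that an Ambro model exists after an alteration of the base. By Theorem \ref{thm:A}(1) this would follow from semistable reduction, which is known in characteristic $0$ \cite{ALT18}. Resolution in characteristic $p$ has recently been announced (see \cite{JS26,Tia26}), but we do not rely on it and keep it as a hypothesis where it is needed. The effective form of the conjecture is not addressed.

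Let us explain the method when $\Delta=0$ and $\omega_{X/S}=f^*\lambda$. The Hasse invariant is a section of $\lambda^{p-1}$, but it vanishes on the non-ordinary fibres. Take instead a relatively ample $L$ and set $V=f_*L$. Multiplying $p$ sections and applying the Cartier operator gives a tensor
$$V^{\otimes p}\longrightarrow F_S^*V\otimes\lambda^{p-1}.$$
Scalars act trivially on such tensors, and every homogeneous $\GL(V)$-invariant polynomial yields a section of a power of $\lambda$. The Hilbert--Mumford criterion shows that these sections do not all vanish at a log canonical fibre having a log resolution. Producing sections from invariants is classical \cite{Mum77,CH88}, and the use of Frobenius traces for positivity in families follows \cite{Pat14}. The new point is to take invariants of the trace itself.

\medskip

The paper is organised as follows. Section \ref{sec:prel} fixes the definitions. Section \ref{sec:git} contains two lemmas in invariant theory. In Section \ref{sec:tensor} we construct the invariants and prove that they do not all vanish. In Section \ref{sec:orders} we compare their orders along a divisor with the coefficients of the moduli part. The three theorems are proved in Section \ref{sec:proofs}.

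\section{Preliminary results}\label{sec:prel}

The field $k$ is algebraically closed of characteristic $p>0$, and $q=p^e$ with $e\geq1$. For an object over an $\Fp$-scheme $S$, the superscript $(q)$ denotes base change by the $e$-th Frobenius of $S$. Thus $(cv)^{(q)}=c^qv^{(q)}$ for a scalar $c$ and a vector $v$. Log resolutions of varieties are projective. They exist in dimension at most $3$ \cite{CP08}.

\subsection{Semistable morphisms and families}

\begin{dfn}
Let $Y$ be a smooth variety over $k$. A projective morphism $(X',D)\to Y$ is \emph{semistable} if, \'etale locally on the source and the target, it has the form
$$\mathbb A^N\to\mathbb A^l,\qquad x\mapsto\Big(\prod_{i\in I_1}x_i,\ldots,\prod_{i\in I_l}x_i\Big).$$
Here the $I_j$ are disjoint and non-empty, and $D$ is a union of hyperplanes $x_i=0$ with $i\notin\bigcup I_j$. It is a \emph{semistable model} of $f\colon(X,\Delta)\to Y$ if $X'$ is birational to $X$ over $Y$ and, on the generic fibre, the crepant transform of $\Delta$ is at most $D$.
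\end{dfn}

Such a morphism is flat, with geometrically reduced fibres and smooth generic fibre. Every component $Z$ of the normalisation of a geometric fibre is smooth, and $\omega_{X'/Y}(D)$ pulls back to $\omega_Z(D_Z)$ for a normal crossings divisor $D_Z$.

\begin{dfn}\label{dfn:family}
A \emph{family of slc pairs} of index dividing $r$ over a Noetherian scheme $S$ consists of a flat projective morphism $f\colon X\to S$, an open set $\iota\colon U\hookrightarrow X$ and a relative effective Cartier divisor $r\Delta$ on $U$, such that:
\begin{enumerate}
\item the geometric fibres are connected, reduced, $S_2$ and of pure dimension $d$;
\item $f|_U$ is Gorenstein and $X\setminus U$ has codimension at least $2$ in each fibre;
\item $\omega_{X/S}=\iota_*\omega_{U/S}$ is coherent and flat over $S$, and commutes with base change;
\item $\omega_{U/S}^r(r\Delta)$ extends to a line bundle $\OO_X(r(K_{X/S}+\Delta))$, and the geometric fibres $(X_s,\Delta_s)$ are slc.
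\end{enumerate}
\end{dfn}

Condition (3) is automatic for Cohen--Macaulay fibres. By \cite[Proposition 3.5]{HK04}, sections over $U$ of a line bundle on $X$, or of its tensor product with $\omega_{X/S}$, extend uniquely to $X$. The same holds on $X^{(q)}$.

\subsection{The Cartier operator}

Let $U\to S$ be flat and Gorenstein of relative dimension $d$, with $S$ over $\Fp$. Write $\omega=\omega_{U/S}$, and let $F\colon U\to U^{(q)}$ be the relative Frobenius. For every line bundle $N$ on $U$, duality for $F$ \cite{Con00} gives an $\OO_{U^{(q)}}$-linear map
$$C\colon F_*(\omega\otimes N^q)\longrightarrow(\omega\otimes N)^{(q)},\qquad C(g^q\eta)=g^{(q)}C(\eta).$$
On the smooth locus this is the iterated Cartier operator, which commutes with base change. In \'etale coordinates, $F_*\omega$ is free on the forms $x^a\,dx$ with $0\le a_i<q$. The operator $C$ sends $(x_1\cdots x_d)^{q-1}dx$ to $(dx)^{(q)}$, and the other basis elements to $0$.

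We use the following consequences of this formula. Over a perfect field we may identify $\eta^{(q)}$ with $\eta$, and we do so for the operator $C_K$ on the top forms of a function field $K/k$.

\begin{itemize}
\item[(C1)] The form $\dlog x=\dlog x_1\wedge\dots\wedge\dlog x_d$ is sent to $(\dlog x)^{(q)}$. If $Z$ is smooth over a perfect field and $D$ has normal crossings, then $C$ maps $F_*\omega_Z(D)$ onto $\omega_Z(D)^{(q)}$.
\item[(C2)] For a divisorial valuation $E$ of $K/k$ we have
$$\ord_E C_K(\zeta)+1\geq(\ord_E\zeta+1)/q.$$
\item[(C3)] Let $K_1/K$ be a separable extension of function fields over $k$. Let $\zeta$ be a top form of $K_1/K$, and write $C(\zeta)=\sum c_l\eta_l^{(q)}$ with $c_l\in K$. Then for every top form $\xi$ of $K/k$,
$$C_{K_1}(\zeta\wedge\xi)=\sum\eta_l\wedge C_K(c_l\xi).$$
\end{itemize}

\subsection{Canonical bundle formula}\label{sub:cbf}

An \emph{lc-trivial fibration} is a surjective morphism $f\colon(X,\Delta)\to Y$ of normal projective varieties, with $\dim Y\geq1$, such that $K_X+\Delta$ is $\Q$-linearly equivalent to a pullback and the generic fibre $(X_K,\Delta_K)$ is log canonical and geometrically integral. Here $K=k(Y)$. We always assume $\Delta_K\geq0$.

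Choose $r>0$ and a section $\theta$ of $\omega_{X_K}^{-r}$ over the regular locus, with divisor $r\Delta_K$. Then $\sigma=\theta^{-1}$ is a rational relative $r$-canonical form.

Let $P$ be a prime divisor on $Y$ with local equation $t$. Set
$$\xi_P=\dlog t\wedge\dlog y_2\wedge\dots\wedge\dlog y_l,$$
where the $y_i$ lift a separating transcendence basis of $k(P)$. A \emph{divisor over} $P$ is a divisorial valuation $E$ of $k(X)$ which restricts to $b_E\ord_P$ on $K$, with $b_E>0$. For a function $h$ and a relative top form $\eta$ put
$$v_E(h)=\frac{\ord_Eh}{b_E},\qquad v_E(\eta)=\frac{\ord_E(\eta\wedge\xi_P)+1}{b_E}.$$
We extend $v_E$ additively to tensor powers. This is the weight function of \cite{MN15}, up to normalisation. The moduli part is given by
\begin{equation}\label{eq:M}
\mult_PM_Y=\frac1r\,\inf_{E\text{ over }P}v_E(\sigma).
\end{equation}

Indeed, over the smooth locus of $Y$ regard $\theta$ as a rational section of $-r(K_X-f^*K_Y)$, and put $\Delta_\theta=\frac1r\ddiv\theta$. This boundary differs from $\Delta$ by a pullback, so it has the same moduli part. As $K_X+\Delta_\theta\sim_\Q f^*K_Y$, that moduli part is $\sum(\gamma_P-1)P$, where $\gamma_P$ is the log canonical threshold of $f^*P$ over the generic point of $P$. Finally, the log discrepancy of $E$ for $\Delta_\theta$ is $b_E(1+v_E(\sigma)/r)$.

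For a normal alteration $\tau\colon Y'\to Y$ with function field $K'$, we define $M_{Y'}$ by \eqref{eq:M}, using the field $k(X)\otimes_KK'$ and the same $\sigma$. A priori these are formal sums with coefficients in $\mathbb R\cup\{-\infty\}$.

\begin{dfn}
The variety $Y$ is an \emph{Ambro model} if $M_Y$ is a $\Q$-Cartier $\Q$-divisor and $M_{Y'}=\tau^*M_Y$ for every normal alteration $\tau$.
\end{dfn}

Over $\mathbb C$ it suffices to ask this for birational $\tau$, see \cite{Amb04} and \cite[Section 2]{Flo21}. In characteristic $p$, birational base changes are not enough even to reach a nef moduli part.

\begin{exa}\label{exa:wild}
Let $\Z/p$ act on $T=\mathbb P^1\times\mathbb P^1$ by $(u_1,u_2)\mapsto(u_1+1,u_2+1)$. The only fixed point is $(\infty,\infty)$. The quotient $Y_0$ has function field $K=k(a,t)$, where $a=u_1^p-u_1$ and $t=(u_1-u_2)^{-1}$. On $\mathbb P^1_K$ take $r=p$ and
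$$\theta=(z^p-z+a)^2\,\partial_z^{\otimes p}.$$
Over $T$ the coordinate $z+u_1$ makes this a constant log canonical pair. Since $T\to Y_0$ is \'etale in codimension one, $M_{Y_0}=0$.

The blow-up of $(\infty,\infty)$ induces the valuation $P$ of $K$ with ring $k[t,b]_{(t)}$, where $b=t^pa$. In the coordinate $x=tz$ we have
$$\theta=t^{-p}(x^p-t^{p-1}x+b)^2\,\partial_x^{\otimes p}.$$
The divisors $t=0$ and $x^p-t^{p-1}x+b=0$ are smooth and transverse, so $\gamma_P=2$. Hence on any resolution $Y\to Y_0$ on which $P$ appears, $M_Y$ is exceptional and has coefficient $1$ along $P$. By the negativity lemma it is not nef.
\end{exa}

\section{Invariants of Frobenius twisted tensors}\label{sec:git}

Let $G$ be a product of general linear groups, acting on a representation defined over $\Fp$. Over an algebraically closed field $\kappa\supset\Fp$, the invariant polynomials are spanned by those defined over $\Fp$. By Haboush's theorem \cite{Hab75} and the Hilbert--Mumford criterion \cite[Theorem 2.1]{MFK94}, if all homogeneous invariants of positive degree vanish at a vector, then some one-parameter subgroup of $G$ sends that vector to $0$ in the limit.

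Fix $1\le n\le q$. For vector spaces $V_0,V_1$ we consider pairs of linear maps
$$\alpha\colon V_0^{\otimes(q-1)}\otimes V_1\to V_1^{(q)},\qquad
\beta\colon V_0^{\otimes(q-n)}\otimes V_1^{\otimes n}\to V_0^{(q)}.$$
By an \emph{invariant} we mean a non-constant bihomogeneous polynomial in $(\alpha,\beta)$, defined over $\Fp$ and invariant under $\GL(V_0)\times\GL(V_1)$. The scalars $(c_0,c_1)$ multiply $\alpha$ by $(c_1/c_0)^{q-1}$ and $\beta$ by $(c_0/c_1)^n$. So every invariant has positive degree in $\beta$.

\begin{lem}\label{lem:git}
Let $(\alpha,\beta)$ be defined over $\kappa$. Assume that there are non-zero subspaces $W_i\subseteq V_i$ with
$$W_1^{(q)}\subseteq\alpha\big(W_0^{\otimes(q-1)}\otimes W_1\big),\qquad
W_0^{(q)}\subseteq\beta\big(W_0^{\otimes(q-n)}\otimes W_1^{\otimes n}\big).$$
Then some invariant does not vanish at $(\alpha,\beta)$.
\end{lem}
\begin{proof}
Otherwise there are $\Z$-gradings of $V_0$ and $V_1$ for which $\alpha$ and $\beta$ strictly raise weights, the weights of $V_i^{(q)}$ being $q$ times those of $V_i$. Let $w_i$ be the least weight of a non-zero homogeneous component of an element of $W_i$. The two inclusions give
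$$qw_1>(q-1)w_0+w_1,\qquad qw_0>(q-n)w_0+nw_1.$$
Thus $w_1>w_0$ and $w_0>w_1$, which is absurd.
\end{proof}

\begin{lem}\label{lem:pointed}
Let $0<a<q$, let $\gamma\colon V^{\otimes a}\to V^{(q)}$ be a surjection over $\kappa$, and let $0\neq\ell\in V^\vee$. Then there is a bihomogeneous $\GL(V)$-invariant polynomial on $\Hom(V^{\otimes a},V^{(q)})\oplus V^\vee$, defined over $\Fp$ and of positive degree in the second variable, which does not vanish at $(\gamma,\ell)$.
\end{lem}
\begin{proof}
A scalar $c$ acts by $(c^{q-a},c^{-1})$. So any non-constant bihomogeneous invariant has positive degree in both variables. If all of them vanish at $(\gamma,\ell)$, there is a grading of $V$ such that $\gamma$ strictly raises weights and $\ell$ kills all vectors of non-negative weight. The least weight $w$ of $V$ satisfies $qw>aw$, by surjectivity. Hence $w>0$ and $\ell=0$, a contradiction.
\end{proof}

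\section{Cartier invariants of log Calabi--Yau pairs}\label{sec:tensor}

Given $r$, fix $q\geq r$ and integers $m>0$ and $1\le n\le r$ with
$$rm=q-1+n.$$
Working with two vector spaces allows $p$ to divide $r$.

\begin{const}\label{const}
Let $f\colon X\to S$ and $U$ satisfy conditions (1)--(3) of Definition \ref{dfn:family}, with $S$ a connected Noetherian $\Fp$-scheme. Let $\lambda$ be a line bundle on $S$, and let $\theta\in H^0(U,\omega_{U/S}^{-r}\otimes f^*\lambda)$. Let $L$ be $f$-ample. For $j\gg0$ the sheaves
$$V_0=f_*L^j,\qquad V_1=f_*(\omega_{X/S}\otimes L^j)$$
are locally free and commute with base change. For local sections $s_i$ of $V_0$ and $\eta,\eta_i$ of $V_1$ put
\begin{align*}
\alpha(s_1,\ldots,s_{q-1},\eta)&=C(s_1\cdots s_{q-1}\,\eta)\in V_1^{(q)},\\
\beta(s_1,\ldots,s_{q-n},\eta_1,\ldots,\eta_n)&=C(\theta^m s_1\cdots s_{q-n}\,\eta_1\cdots\eta_n)\in V_0^{(q)}\otimes\lambda^m.
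\end{align*}
The second line makes sense because $\omega^{n-rm}\otimes L^{qj}=\omega\otimes(\omega^{-1}\otimes L^j)^q$. The values are first defined on $U^{(q)}$, and then extended to $X^{(q)}$. Both maps commute with restriction to the geometric fibres, since this can be checked on the smooth locus.

Let $I$ be an invariant, of degree $b$ in $\beta$. Evaluating $I$ in local frames of $V_0$, $V_1$ and $\lambda$ gives a global section
$$I(\alpha,\beta)\in H^0(S,\lambda^{w}),\qquad w=mb>0.$$
These sections, for all large $j$ and all $I$, are the \emph{Cartier invariants} of $\theta$, and $w$ is their \emph{weight}. Replacing $\theta$ with $c\theta$ multiplies a Cartier invariant by $c^w$.
\end{const}

In the next lemma, a product of subspaces means the span of the products.

\begin{lem}\label{lem:W}
Let $Z$ be a smooth projective variety over an algebraically closed field $\kappa\supset\Fp$, and let $D$ be a normal crossings divisor. Let $\theta^{-1}$ be a non-zero section of $\omega_Z(D)^r$. Then there are non-zero finite dimensional spaces $W_0$ of rational functions and $W_1$ of rational top forms such that
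\begin{equation}\label{eq:W}
W_1^{(q)}\subseteq C(W_0^{q-1}W_1),\qquad W_0^{(q)}\subseteq C(\theta^mW_0^{q-n}W_1^n).
\end{equation}
These inclusions persist if $W_0$ and $W_1$ are multiplied by the same non-zero rational section of a line bundle.
\end{lem}
\begin{proof}
Write $\Omega=\omega_Z(D)$. Let $A$ be a high power of an ample line bundle, and set $W_0=H^0(Z,A)$ and $W_1=H^0(Z,\Omega\otimes A)$. Serre vanishing for twists of the ideal of the diagonal of $Z^q$ gives
$$W_0^{q-1}W_1=H^0(\Omega\otimes A^q),\qquad W_0^{q-n}W_1^n=H^0(\Omega^n\otimes A^q).$$
Since $\theta^{-m}$ is a regular section of $\Omega^{q-1+n}$, we get
$$\theta^mW_0^{q-n}W_1^n\supseteq H^0(\Omega^{1-q}\otimes A^q).$$
By (C1) and Serre vanishing for the kernel of $F_*\Omega\to\Omega^{(q)}$, the map
$$C\colon H^0(\Omega\otimes N^q)\to H^0(\Omega\otimes N)^{(q)}$$
is onto for $N=A$ and for $N=\Omega^{-1}\otimes A$. This proves \eqref{eq:W}. The last assertion follows from $C(g^q\eta)=g^{(q)}C(\eta)$. It allows us to trivialise $A$ at the generic point.
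\end{proof}

\begin{pro}\label{pro:nonzero}
In Construction \ref{const}, let $s$ be a geometric point of $S$. Assume that an irreducible component of $X_s$ is birational to a smooth projective $Z$ on which $\theta_s^{-1}$ is a non-zero section of $\omega_Z(D)^r$, with $D$ a normal crossings divisor. Then some Cartier invariant does not vanish at $s$.
\end{pro}
\begin{proof}
Take $W_0,W_1$ as in Lemma \ref{lem:W}. Extend their elements by zero on the other components, to rational sections of $\OO_{X_s}$ and $\omega_{X_s}$. The local functions $h$ with $hW_0\subseteq\OO_{X_s}$ and $hW_1\subseteq\omega_{X_s}$ form a coherent ideal $\mathcal J$, which is trivial at the generic points.

For $j\gg0$ there is $g\in H^0(X_s,\mathcal J\otimes L^j)$ which is non-zero on the given component. Then $gW_i$ is a non-zero subspace of the fibre of $V_i$ at $s$. By \eqref{eq:W} we can apply Lemma \ref{lem:git}.
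\end{proof}

\section{Orders of the invariants along a divisor}\label{sec:orders}

We return to the notation of \S\ref{sub:cbf}. Construction \ref{const} applies to $X_K$ over $K$, with $\lambda$ trivial, so the Cartier invariants are now elements of $K$. A rational section of $L$ identifies $V_0$ with a space of functions and $V_1$ with a space of relative top forms.

The Cartier invariants do not change under extension of $K$. The next three results and their proofs hold for a divisorial valuation $P$ of any finite extension of $K$. To simplify the notation we write them for $K$.

\begin{lem}\label{lem:orth}
Let $E$ be a divisor over $P$, and let $V$ be a finite dimensional $K$-space of relative top forms. Then $V$ has a basis $(\eta_l)$ which is orthogonal, that is,
$$v_E\Big(\sum u_l\eta_l\Big)=\min_l v_E(u_l\eta_l)\quad\text{for all }u_l\in K.$$
For such a basis and any power $q$ of $p$, if $C(\zeta)=\sum c_l\eta_l^{(q)}$ with $c_l\in K$, then
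$$\ord_Pc_l+q\,v_E(\eta_l)\geq v_E(\zeta)\quad\text{for all }l.$$
\end{lem}
\begin{proof}
The ring $\OO_E\otimes_{\OO_P}\widehat\OO_P$ is Noetherian, and it is a domain because $X_K$ is geometrically integral. A uniformiser of $\OO_E$ generates a maximal ideal of it. Hence $v_E$ extends to a norm on $V\otimes_K\widehat K$. A finite dimensional normed space over a complete discretely valued field has an orthogonal basis. Orthogonality survives small perturbations, so we can take this basis in $V$.

Suppose $c_l\neq0$ and apply (C3) with $\xi=\xi_P/c_l$. As $C_K(\xi_P)=\xi_P$, we get
$$C_{k(X)}(c_l^{-1}\zeta\wedge\xi_P)=\Big(\sum u_i\eta_i\Big)\wedge\xi_P,\qquad u_i\in K,\quad u_l=1.$$
Orthogonality and (C2) now give
$$v_E(\eta_l)\geq v_E\Big(\sum u_i\eta_i\Big)\geq\frac{v_E(\zeta)-\ord_Pc_l}{q},$$
as required.
\end{proof}

\begin{pro}\label{pro:regular}
Let $a$ be a Cartier invariant of weight $w$. Then
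$$\ord_Pa\geq-w\,v_E(\sigma)$$
for every divisor $E$ over $P$. In particular, if $a\neq0$, then $\ddiv a+rwM_{Y'}\geq0$ on every normal alteration $Y'$ of $Y$.
\end{pro}
\begin{proof}
Choose orthogonal bases of $V_0$ and $V_1$. For $V_0$ we apply Lemma \ref{lem:orth} to $V_0\eta_0$, where $\eta_0$ is any non-zero relative top form.

Each coordinate $c$ of $\alpha$ or $\beta$ is indexed by basis vectors $e_1,\ldots,e_q$ in the source and a basis vector $e$ in the target. We claim that
\begin{equation}\label{eq:coord}
\ord_Pc\ \geq\ \sum_{i=1}^qv_E(e_i)-q\,v_E(e)+
\begin{cases}0&\text{for }\alpha,\\ m\,v_E(\theta)&\text{for }\beta.\end{cases}
\end{equation}
For $\alpha$ this is Lemma \ref{lem:orth} with $\zeta=e_1\cdots e_q$. For $\beta$ it is the same lemma with $\zeta=\eta_0^q\theta^me_1\cdots e_q$.

Write $a=I(\alpha,\beta)$. Every monomial of $I$ is invariant under the diagonal torus. Thus, in such a monomial, each basis vector occurs $q$ times as often in the source as in the target. When we add up \eqref{eq:coord} over the factors of the monomial, the values of the basis vectors cancel. What remains is $w\,v_E(\theta)=-w\,v_E(\sigma)$.
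\end{proof}

We call $E$ \emph{smooth} over $P$ if $\OO_E$ is the local ring, at the generic point of the special fibre, of a smooth $\OO_P$-scheme with geometrically integral special fibre. Then $v_E$ is the usual order of vanishing of relative forms. Let $\bar\sigma$ be the restriction of $t^{-v_E(\sigma)}\sigma$ to the special fibre. We call a smooth $E$ \emph{logarithmic} if the geometric special fibre is birational to a smooth projective $Z$ with $\bar\sigma\in H^0(Z,\omega_Z(D)^r)$, for some normal crossings divisor $D$.

\begin{pro}\label{pro:sharp}
If $E$ is logarithmic over $P$, then there is a Cartier invariant $a$, of some weight $w$, with $\ord_Pa=-w\,v_E(\sigma)$.
\end{pro}
\begin{proof}
After multiplying $\theta$ by a power of $t$ we may assume $v_E(\theta)=0$. Since $b_E=1$, we can choose orthogonal bases of $V_0$ and $V_1$ on which $v_E$ vanishes. By \eqref{eq:coord}, the coordinates of $\alpha$ and $\beta$ lie in $\OO_P$.

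Let $\kappa$ be the algebraic closure of $k(P)$. The restrictions of the basis vectors to the special fibre are linearly independent over $k(P)$, hence over $\kappa$. They span a space $\bar V_0(j)$ of rational functions on $Z$ and a space $\bar V_1(j)$ of rational top forms on $Z$. The Cartier operator of a smooth scheme commutes with base change. So the reductions of $\alpha$ and $\beta$ are given on these spaces by the formulas of Construction \ref{const}, with $\bar\sigma^{-1}$ in place of $\theta$.

The sum $\bigoplus_j\bar V_0(j)$ is a graded domain, and $\bigoplus_j\bar V_1(j)$ is a module over it. Every unit of $\OO_E$ is a quotient of two sections of some $L^j$, which we can scale so that $v_E$ vanishes on both. Hence every element of $\kappa(Z)$ is a quotient of two elements of some $\bar V_0(j)$.

Take $W_0,W_1$ as in Lemma \ref{lem:W}, and non-zero elements $s\in\bar V_0(j_0)$ and $\eta\in\bar V_1(j_0)$ for a large $j_0$. The spaces $W_0$ and $W_1s/\eta$ consist of functions. So they have a common denominator $h\in\bar V_0(j_1)$, which multiplies both into $\bar V_0(j_1)$. Then
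$$hsW_i\subseteq\bar V_i(j_0+j_1)\quad\text{for }i=0,1.$$
By Lemma \ref{lem:git}, for $j=j_0+j_1$ some invariant is non-zero on the reduction of $(\alpha,\beta)$. Its value at $(\alpha,\beta)$ is a unit of $\OO_P$.
\end{proof}

On an Ambro model, logarithmic divisors can be found after a finite base change.

\begin{pro}\label{pro:ambro}
Assume that $Y$ is an Ambro model and that log resolutions exist in dimension $d$. Let $P$ be a divisorial valuation of $K$ for which the infimum in \eqref{eq:M} is attained. Then there are a finite extension $K'/K$, an extension $P'$ of $P$, and a logarithmic divisor $E'$ over $P'$ which attains the infimum for $P'$.
\end{pro}
\begin{proof}
\emph{Step 1.} Let $E$ attain the infimum. By the reduced fibre theorem \cite[Tag 09IL]{Stacks}, after a finite extension $K'/K$ the normalised base change of a flat finite type model over $\OO_P$ is smooth at the generic points of its special fibres. Take a model on which $E$ appears, and enlarge $K'$ so that the components of these fibres are geometrically irreducible. We obtain an extension $E'$ of $E$ which is smooth over an extension $P'$ of $P$.

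Under a further finite extension $E'$ stays smooth, and $v_{E'}(\sigma)$ is multiplied by the ramification index. The infimum is multiplied by the same number, as $Y$ is an Ambro model.

\medskip

\emph{Step 2.} We prove that $E'$ attains the infimum. In this step we rescale all valuations so that they extend $\ord_P$, and we write $v$ for the resulting valuation of $K'$. The number $\delta=v_{E'}(\eta)-v_E(\eta)$ is the same for all non-zero top forms $\eta$ of $k(X)/K$. It is enough to show that $\delta\le0$.

Let $U$ be a smooth $\OO_{P'}$-scheme defining $E'$, and let $q$ be any power of $p$. Let $v'$ be the order of relative forms along the special fibre of $U^{(q)}$, so that
$$v'(c\,\eta^{(q)})=v(c)+q\,v_{E'}(\eta).$$
Lemma \ref{lem:orth} gives $v'(C\zeta)\geq q\delta+v_E(\zeta)$ for every top form $\zeta$ of $k(X)/K$.

Choose units $x_1,\ldots,x_d$ which are \'etale coordinates at the generic point of $E'$. Write $\dlog x=\sum u_i\zeta_i$, with $u_i\in K'$ and with $\zeta_i$ top forms of $k(X)/K$. By (C1),
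$$0=v'(C\dlog x)\geq q\delta+\min_i\big(v(u_i)+v_E(\zeta_i)\big).$$
Letting $q\to\infty$ gives $\delta\le0$.

\medskip

\emph{Step 3.} We prove that $E'$ is logarithmic. Let $t$ be a uniformiser at $P'$, and scale $\sigma$ by a power of $t$ so that the infimum is $0$. Let $Z$ be a smooth projective model of the geometric special fibre on which $\ddiv\bar\sigma$ has normal crossings support. Suppose that $\bar\sigma$ has order $c<-r$ along a prime divisor $\Gamma$. By Step 1 we may enlarge $K'$ so that $Z$, $\Gamma$ and the birational identification are defined over $k(P')$.

Choose a normal model over $\OO_{P'}$ on which $E'$ is a divisor and the centre of $\Gamma$ has codimension two. Localise at this centre and apply resolution of excellent surfaces \cite{Lip78}. We get a regular local ring of dimension two with parameters $z_1,z_2$, such that $E'$ is $z_1=0$, the closed point is $\Gamma$, and the divisor of $\sigma\wedge\xi_{P'}^{\otimes r}$ is supported on $z_1z_2=0$.

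This pluricanonical form has order $-r$ along $z_1=0$. Its residue there is the product of $\bar\sigma$ with a pluricanonical form on $P'$. So its order along $z_2=0$ is $c$. On the exceptional divisor $E''$ of the blow-up of the closed point, its order is $(-r+c)+r=c$. Thus
$$v_{E''}(\sigma)=\frac{c+r}{b_{E''}}<0,$$
although the infimum is $0$. This contradiction completes the proof.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

On a Noetherian scheme, a line bundle is semiample once at each closed point some section of some positive power does not vanish. We use this throughout.

\begin{proof}[Proof of Theorem \ref{thm:A}]
(1) Let $g\colon(X',D)\to Y$ be a semistable model. Then $\sigma$ is a rational section of $\omega_{X'/Y}(D)^r$ which is regular on the generic fibre. Let $\Lambda$ be the divisor on $Y$ whose coefficient at $P$ is the least order of $\sigma$ along a component of $g^*P$. For such a component $E$ that order is $v_E(\sigma)$. So Proposition \ref{pro:regular} shows that the Cartier invariants of weight $w$ are sections of $\OO_Y(w\Lambda)$.

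Fix a closed point $y$. After multiplying $\theta$ by a local equation of $\Lambda$, we may assume that $\Lambda=0$ near $y$. Then all the Cartier invariants are regular at $y$, and $\sigma$ is regular over a neighbourhood of $y$.

Let $P$ be the exceptional divisor of the blow-up of $y$. The scheme $X'\times_Y\operatorname{Spec}\OO_P$ is normal, and its special fibre is $X'_y\otimes_kk(P)$. The components of this fibre are smooth divisors over $P$. Choose one of them, $E$, for which $c=v_E(\sigma)\geq0$ is least. Then $t^{-c}\sigma$ is regular. It restricts to a non-zero section of $\omega_Z(D_Z)^r$ on the normalisation $Z$ of that component, so $E$ is logarithmic.

Proposition \ref{pro:sharp} gives a Cartier invariant $a$ with $\ord_Pa=-wc$. Since $a$ is regular at $y$, we conclude that $c=0$ and $a(y)\neq0$. Therefore $\Lambda$ is semiample.

It remains to show that $rM_{Y'}=\tau^*\Lambda$ for every normal alteration $\tau\colon Y'\to Y$. Let $P'$ be a prime divisor on $Y'$. Choose the point $y$ in $\tau(P')$ and normalise $\theta$ as above. Since $a$ is a unit at $P'$, Proposition \ref{pro:regular} gives $\mult_{P'}M_{Y'}\geq0$.

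Since $c=0$, the fibre $X'_y$ meets the open subset of $X'\setminus D$ where $g$ is smooth and $\sigma$ is invertible. The image of this set is open, so it contains the generic point of $\tau(P')$. This yields a divisor $E'$ over $P'$ with $v_{E'}(\sigma)=0$. Hence $\mult_{P'}M_{Y'}=0$, as required.

\medskip

(2) Let $y\in Y$ be a closed point, and let $P$ be a divisorial valuation centred at $y$. There is a regular proper model of $k(X)$ over $\OO_P$ on which the special fibre and the divisor of $\sigma\wedge\xi_P^{\otimes r}$ have simple normal crossings support. This holds by assumption, or by \cite{CP19,CJS20} if $d\le2$. Since the generic fibre is log canonical, the infimum in \eqref{eq:M} is attained on a component of the special fibre.

By Propositions \ref{pro:ambro} and \ref{pro:sharp}, there are a normal alteration $\tau\colon Y'\to Y$, a prime divisor $P'$ with $\tau(P')=\{y\}$, and a Cartier invariant $a$ of weight $w$ such that
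$$\mult_{P'}\tau^*(\ddiv a+rwM_Y)=0.$$
The divisor $\ddiv a+rwM_Y$ is $\Q$-Cartier, and it is effective by Proposition \ref{pro:regular}. Hence its support does not contain $y$, and $M_Y$ is semiample.

\medskip

(3) By Proposition \ref{pro:nonzero} there is a non-zero Cartier invariant $a$. By Proposition \ref{pro:regular}, $\ddiv a+rwM_Y\geq0$. Over all but finitely many $P$ there is a divisor $E$ with $v_E(\sigma)=0$. So $M_Y$ is an $\mathbb R$-divisor, and its degree is non-negative. If the degree is zero, then $rwM_Y=-\ddiv a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
(1) We may assume that $S$ is connected. The equation of $r\Delta$ is a section $\theta$ of $\omega_{U/S}^{-r}\otimes f^*\lambda$, so Construction \ref{const} gives sections of positive powers of $\lambda$.

Let $s$ be a geometric point over a closed point of $S$. Let $Z$ be a log resolution of a component of the normalisation of $(X_s,\Delta_s)$, with the conductor included in the boundary. The divisor of $\theta_s^{-1}$ on $Z$ is $-r$ times the crepant boundary. The coefficients of that boundary are at most $1$, because the fibre is slc. By Proposition \ref{pro:nonzero}, one of our sections does not vanish at $s$.

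\medskip

(2) We use \cite[Theorem 1.2]{Wit24}: a line bundle on a scheme proper over an excellent base is relatively semiample if it is so in characteristic zero and on every fibre of positive residue characteristic. By (1), $\lambda$ is semiample on $S\otimes\Fp$ for every $p\nmid N$. As $\operatorname{Spec}\Z[1/N]$ is affine, it remains to treat $S_\Q$, or equivalently $S_{\mathbb C}$.

Let $Y$ be any projective resolution of a component of $S_{\mathbb C}$. The base change $X_Y$ is normal, and
$$r(K_{X_Y}+\Delta_Y)\sim f_Y^*(rK_Y+\lambda_Y).$$
The fibres are reduced and slc. So inversion of adjunction \cite{Kaw07} gives $\gamma_P=1$ for every prime divisor $P\subset Y$. Hence $rM_Y\sim_\Q\lambda_Y$ on every such $Y$.

Over $\mathbb C$, the moduli part of an lc-trivial fibration with generically effective boundary is b-semiample \cite[Theorem 1.5]{BFMT25}. Thus $\lambda_Y$ is semiample for some $Y$. Since $S_{\mathbb C}$ is normal, $\lambda$ is semiample on $S_{\mathbb C}$.
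\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We may assume that $S$ is connected. Let $\MM=\OO_X(r(K_{X/S}+\Delta))$ with $p\nmid r$. For $q\equiv1\pmod r$, the restriction of $\MM^{-(q-1)/r}$ to $U$ is a subsheaf of $\omega_{U/S}^{1-q}$. So $C$ extends to a map
$$\varphi_q\colon F_*\MM^{-(q-1)/r}\to\OO_{X^{(q)}}.$$
Sharp $F$-purity means that these maps are surjective on the geometric fibres.

Let $x$ be a geometric point of $X$ over $s$, and fix a power $q_0\equiv1\pmod r$ of $p$. By Serre vanishing there is $N_0\geq1$ such that
\begin{equation}\label{eq:onto}
H^0\big(X_s,\MM^{qN-(q-1)/r}\big)\longrightarrow H^0(X_s,\MM^N)^{(q)}
\end{equation}
is onto for $q=q_0$ and all $N\geq N_0$. Since $q_0N-(q_0-1)/r\geq N$, we can compose these maps. So \eqref{eq:onto} is onto for every power $q$ of $q_0$.

Choose $N\geq N_0$ prime to $p$. Take it so large that $V=f_*\MM^N$ is locally free and commutes with base change, and that $\MM^N|_{X_s}$ is very ample with section ring generated in degree one. Then choose a power $q$ of $q_0$ with $q\equiv1\pmod{rN}$, and put
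$$a=q-\frac{q-1}{rN}<q.$$
Multiplication followed by $\varphi_q$ gives a map $\gamma\colon V^{\otimes a}\to V^{(q)}$ on $S$, which is onto at $s$. The evaluation map $\ell\colon f^*V\to\MM^N$ is non-zero at $x$.

Let $I$ be the polynomial given by Lemma \ref{lem:pointed} at $x$, and let $b>0$ be its degree in the second variable. Then $I(f^*\gamma,\ell)$ is a global section of $\MM^{Nb}$ which does not vanish at $x$.
\end{proof}

\begin{thebibliography}{BFMT25}

\bibitem[ALT18]{ALT18} K.~Adiprasito, G.~Liu and M.~Temkin, \emph{Semistable reduction in characteristic $0$}, arXiv:1810.03131.

\bibitem[Amb04]{Amb04} F.~Ambro, \emph{Shokurov's boundary property}, J. Differential Geom. \textbf{67} (2004).

\bibitem[Amb05]{Amb05} F.~Ambro, \emph{The moduli b-divisor of an lc-trivial fibration}, Compos. Math. \textbf{141} (2005).

\bibitem[ACSS21]{ACSS21} F.~Ambro, P.~Cascini, V.~V.~Shokurov and C.~Spicer, \emph{Positivity of the moduli part}, arXiv:2111.00423.

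\bibitem[BFMT25]{BFMT25} B.~Bakker, S.~Filipazzi, M.~Mauri and J.~Tsimerman, \emph{Baily--Borel compactifications of period images and the b-semiampleness conjecture}, arXiv:2508.19215.

\bibitem[Ben23]{Ben23} M.~Benozzo, \emph{On the canonical bundle formula in positive characteristic}, arXiv:2305.19841.

\bibitem[CTX15]{CTX15} P.~Cascini, H.~Tanaka and C.~Xu, \emph{On base point freeness in positive characteristic}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{48} (2015).

\bibitem[Con00]{Con00} B.~Conrad, \emph{Grothendieck duality and base change}, Lecture Notes in Math. 1750, Springer, 2000.

\bibitem[CH88]{CH88} M.~Cornalba and J.~Harris, \emph{Divisor classes associated to families of stable varieties, with applications to the moduli space of curves}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{21} (1988).

\bibitem[CJS20]{CJS20} V.~Cossart, U.~Jannsen and S.~Saito, \emph{Desingularization: invariants and strategy}, Lecture Notes in Math. 2270, Springer, 2020.

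\bibitem[CP08]{CP08} V.~Cossart and O.~Piltant, \emph{Resolution of singularities of threefolds in positive characteristic I, II}, J. Algebra \textbf{320} (2008) and \textbf{321} (2009).

\bibitem[CP19]{CP19} V.~Cossart and O.~Piltant, \emph{Resolution of singularities of arithmetical threefolds}, J. Algebra \textbf{529} (2019).

\bibitem[DS17]{DS17} O.~Das and K.~Schwede, \emph{The $F$-different and a canonical bundle formula}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{17} (2017).

\bibitem[Flo21]{Flo21} E.~Floris, \emph{On the restriction of the moduli part to a reduced divisor}, arXiv preprint, November 2021.

\bibitem[FL19]{FL19} E.~Floris and V.~Lazi\'c, \emph{On the B-Semiampleness Conjecture}, \'Epijournal G\'eom. Alg\'ebrique \textbf{3} (2019).

\bibitem[Hab75]{Hab75} W.~J.~Haboush, \emph{Reductive groups are geometrically reductive}, Ann. of Math. \textbf{102} (1975).

\bibitem[HK04]{HK04} B.~Hassett and S.~Kov\'acs, \emph{Reflexive pull-backs and base extension}, J. Algebraic Geom. \textbf{13} (2004).

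\bibitem[HLS26]{HLS26} Z.~Hu, K.~Liu and Y.~Shen, \emph{Semiampleness of Hodge line bundles and b-semiampleness of the moduli part}, arXiv:2611.12744.

\bibitem[JS26]{JS26} \emph{Report on the first Jane Street Math+AI Workshop}, arXiv:2612.50916.

\bibitem[Kaw07]{Kaw07} M.~Kawakita, \emph{Inversion of adjunction on log canonicity}, Invent. Math. \textbf{167} (2007).

\bibitem[Kaw98]{Kaw98} Y.~Kawamata, \emph{Subadjunction of log canonical divisors II}, Amer. J. Math. \textbf{120} (1998).

\bibitem[Kee99]{Kee99} S.~Keel, \emph{Basepoint freeness for nef and big line bundles in positive characteristic}, Ann. of Math. \textbf{149} (1999).

\bibitem[Lip78]{Lip78} J.~Lipman, \emph{Desingularization of two-dimensional schemes}, Ann. of Math. \textbf{107} (1978).

\bibitem[Mum77]{Mum77} D.~Mumford, \emph{Stability of projective varieties}, Enseign. Math. \textbf{23} (1977).

\bibitem[MFK94]{MFK94} D.~Mumford, J.~Fogarty and F.~Kirwan, \emph{Geometric invariant theory}, third edition, Springer, 1994.

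\bibitem[MN15]{MN15} M.~Musta\c t\u a and J.~Nicaise, \emph{Weight functions on non-Archimedean analytic spaces and the Kontsevich--Soibelman skeleton}, Algebr. Geom. \textbf{2} (2015).

\bibitem[Pat14]{Pat14} Zs.~Patakfalvi, \emph{Semi-positivity in positive characteristics}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{47} (2014).

\bibitem[PS09]{PS09} Yu.~G.~Prokhorov and V.~V.~Shokurov, \emph{Towards the second main theorem on complements}, J. Algebraic Geom. \textbf{18} (2009).

\bibitem[Sta]{Stacks} The Stacks Project Authors, \emph{The Stacks Project}.

\bibitem[Tia26]{Tia26} C.~Tian, \emph{Resolution of singularities in positive characteristic: Frobenius--Hasse towers and exceptional-history descent}, arXiv:2608.20066.

\bibitem[Wit21]{Wit21} J.~Witaszek, \emph{On the canonical bundle formula and log abundance in positive characteristic}, Math. Ann. \textbf{381} (2021).

\bibitem[Wit24]{Wit24} J.~Witaszek, \emph{Relative semiampleness in mixed characteristic}, Duke Math. J. \textbf{173} (2024), 1631--1675.

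\end{thebibliography}

\end{document}
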